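\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\cE}{{\cal E}}
\newcommand{\cC}{{\cal C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}

\title{\bf Thermal operators and the locality of cutting pairs\\
in Ising percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the representation of the Ising energy by the non-cutting bonds
of the Fortuin-Kasteleyn clusters holds configuration by configuration, up to
a sub-Gaussian remainder of order $\sqrt N$, on every graph with $N$ links and
at every temperature. The variance of the number of these bonds carries the
whole divergence of the specific heat. The remaining term, which counts cutting
pairs, is local: its tail is bounded by a power which is the same for all
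graphs and all cluster weights $q\ge1$. For $q=1$ it follows that the free
energy of bond percolation on $\mathbb Z^d$ has a H\"older continuous second
derivative in every dimension.
\end{abstract}

\section{Introduction}

The Fortuin-Kasteleyn (FK) mapping~\cite{fk} turns the Ising model into a model
of random clusters, and its observables into geometric quantities. For the
thermal sector the relevant geometry was identified by Caselle and
Gliozzi~\cite{cg}. Call a bond {\sl black} if it lies on a loop of the FK graph,
and call two black bonds a {\sl cutting pair} if removing both splits their
cluster. They found that on a graph with $N$ links the mean of the energy
$\cE=\sum_{\bra xy\ket}s_xs_y$ is fixed by the number $N_B$ of black bonds,
\begin{equation}
\bra\cE\ket=\frac{\bra N_B\ket}{\sinh2\beta}+N\tanh\beta ,
\label{cgmean}
\end{equation}
and they expressed the specific heat $C=\Var\,\cE$ through the variance of $N_B$
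and the mean number of cutting pairs. These relations were extended to the
Potts model in~\cite{cgn}. El\c{c}i, Weigel and Fytas~\cite{ewf} derived first
and second order identities for all cluster weights $q$, and studied their size
dependence by conformal field theory and simulations.

All these exact results are identities between expectation values. They do not
say how closely $N_B$ follows the energy in a single configuration. Nor do they
state how the specific heat is shared between $\Var\,N_B$ and the cutting pairs,
whose number can be of order $N^2$. The issue is a real one: in two dimensions
ref.~\cite{ewf} finds a divergence of non-thermal origin for $q<0.2315\ldots$

In this paper we answer both questions. For the energy we prove
(sect.~\ref{energy}) that {\em on every finite graph, for every $\beta>0$ and
every real $\theta$,}
\begin{equation}
\cE=\frac{N_B}{\sinh2\beta}+N\tanh\beta+\Delta ,\qquad
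\bra e^{\theta\Delta}\ket\le e^{2\theta^2N/p^2},
\label{res1}
\end{equation}
where $p=1-e^{-2\beta}$. Eq.~(\ref{cgmean}) is the first order in $\theta$ of this
inequality. For the specific heat we prove (sect.~\ref{heat}) that {\em on every
finite graph}
\begin{equation}
C=\frac{\Var\,N_B}{\sinh^22\beta}+N\,\Gamma ,\qquad
|\Gamma|\le\frac{6}{\sinh2\beta},
\label{res2}
\end{equation}
{\em and that on periodic hypercubic lattices of any dimension $\Gamma$ converges
in the thermodynamic limit, locally uniformly in $\beta>0$, to a continuous
function.} The critical point is included.

Two further results of the analysis have an interest beyond the Ising model.

First, cutting pairs are local (sect.~\ref{pairs}). Let $H_2^{(n)}$ be the set of
cutting pairs which leave at least $n$ sites in each of the two parts.
{\em There is an absolute constant $\lambda>0$ such that on every finite graph,
for all real $q\ge1$ and all $n\ge1$,}
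\begin{equation}
\bra N(H_2^{(n)})\ket\le K_p\,q\,N\,n^{-\lambda}.
\label{res3}
\end{equation}
Here $N(\cdot)$ counts the elements of a set, and $K_p$ depends only on $p$ and is
bounded on compact subsets of $(0,1)$. Most of the work goes into this estimate.

Second, for $q=1$ the cutting pairs give the second derivative of the
percolation free energy $\kappa(p)$, the mean number of clusters per site. We
deduce (sect.~\ref{perc}) that {\em for bond percolation on $\mathbb Z^d$, in
every dimension, $\kappa$ is twice differentiable on $(0,1)$ and $\kappa''$ is
locally H\"older continuous with exponent $\lambda/6$.} In this sense the
specific heat exponent $\alpha$ of percolation is strictly negative. The
existence of $\kappa''$ at $p_c$ has long been expected~\cite{gperc}, and was
proved for planar lattices by Kesten~\cite{kesten}. For general $d$, Aizenman,
Kesten and Newman~\cite{akn} proved that $\kappa'$ is continuous and bounded
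$\alpha$ in terms of other exponents. We know of no earlier proof of the
existence of $\kappa''$ in all dimensions.

The method of~\cite{akn}, in the form given to it by Hutchcroft~\cite{h1}, is
one of our tools. It bounds by $n^{-1/2}$ the density of links between distinct
clusters of size at least $n$, which is just too weak for our purpose. The power
can be improved if the cluster size is known to have a power-law
tail~\cite{h2}. Such a decay has recently been proved for critical percolation
on $\mathbb Z^d$ by Feng~\cite{feng}, and it may offer another route to $\kappa''$
on those lattices. We assume no decay, since eq.~(\ref{res3}) has to cover
arbitrary graphs, ordered phases and first order transitions. The power is
gained instead by an exact renormalization of chains of cutting bonds.

The plan of the paper is the following. Sect.~\ref{ising} fixes the notation and
sect.~\ref{structure} collects the topological notions. In sect.~\ref{chains} we
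bound the number of long chains in independent percolation, and in
sect.~\ref{pairs} we deduce eq.~(\ref{res3}). The thermal observables are treated
in sect.~\ref{thermal}, and sect.~\ref{conclu} contains our conclusions.

\section{Ising model}
\label{ising}

Let $\Lambda$ be a finite graph with $N$ links. The spins $s_x=\pm1$ have weight
$e^{\beta\cE}$, where $\cE=\sum_es_e$ and $s_e=s_xs_y$ for the link $e=\bra xy\ket$.
Signs and normalizations are those of~\cite{cg}.

\subsection{The percolation mapping}

The FK measure gives a spanning subgraph $G$, with $N_G$ bonds and $c(G)$
clusters, the weight $v^{N_G}q^{c(G)}$. We take $q\ge1$ and write
\[
p=1-e^{-2\beta},\qquad v=\frac p{1-p},\qquad \tau=\frac v{v+q},\qquad
\rho=\frac\tau p\le1 .
\]
The Ising model is the case $q=2$, where $\tau=\tanh\beta$. Spins and bonds then
have a joint law~\cite{es}: given the spins, each of the $N_+=(N+\cE)/2$ links
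with $s_e=1$ is a bond independently with probability $p$. Eq.~(\ref{res1}) refers
to this law. We shall use three known facts.

\begin{itemize}
\item Given the rest of $G$, the link $e$ is a bond with probability $\pi_e$, where
$\pi_e=p$ if its ends are connected in $G\setminus e$ and $\pi_e=\tau$ otherwise.

\item Select each cluster independently with probability $1/q$. A selected
cluster has weight $q\cdot q^{-1}=1$. Hence, given the set of selected sites, the
bonds inside it form an independent percolation with parameter $p$~\cite{cm}.

\item Let $\chi_e$ be the indicator that $e$ is a black bond, $H_2$ the set of
cutting pairs, and $S=\sinh2\beta$. For $q=2$ and $e\ne f$, the one-link and
two-link relations of~\cite[sect.~6]{cg} read
\begin{equation}
S\bra s_e-\tau\ket=\bra\chi_e\ket,\qquad
S^2\bra(s_e-\tau)(s_f-\tau)\ket=\bra\chi_e\chi_f\ket+\PP(\{e,f\}\in H_2).
\label{cglinks}
\end{equation}
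\end{itemize}
Our black bonds are all those of the graph $G_0$ of~\cite{cg}; winding plays no
role.

\section{Cluster structure}
\label{structure}

Consider a finite configuration of bonds. Parallel bonds are allowed, and two of
them form a loop. Each site has a mass $m_x>0$. We write $m(W)$ for the total
mass of a set $W$, and $\cC_x$ for the cluster of $x$.

A bond which is not black is {\sl grey}. Its removal splits its cluster into two
{\sl sides}. A {\sl chain from $x$} is a set of grey bonds which all separate $x$
from one and the same site of $\cC_x$; they are ordered by their distance from
$x$. The {\sl height} of $x$ is the largest size of a chain from $x$. The
{\sl depth} of a grey bond is the smaller of the heights of its two ends, after
the bond itself has been removed.

Contracting the black bonds turns each cluster into a tree. We root it at a
centroid, that is, at a vertex whose removal leaves no component with more than
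half of the mass. Every grey bond $b$ then has a {\sl lower} side, away from the
root, whose mass $w(b)$ is at most half that of the cluster. Let $h(b)$ be the
height of the lower end of $b$ within this side. Then
\begin{equation}
\#\{b:\ h(b)\ge k\}\le\#\{b:\ b\text{ has depth}\ge\lfloor k/2\rfloor\}.
\label{hd}
\end{equation}
Indeed, descending $\lfloor k/2\rfloor$ steps from $b$ along a longest chain maps
the first set into the second, and the map is injective because ancestors are
unique.

Two black bonds form a cutting pair exactly when they lie on the same loops.
This is an equivalence relation, whose classes we call {\sl necklaces}. If one
bond of a necklace is removed, the others become a chain, in the order in which
they appear along any loop through them.

\subsection{Stability under dilution}
\label{dilution}

Delete each bond independently with probability $\epsilon$; any prescribed set of
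bonds may be exempt. For every site $x$ and integer $k\ge1$:
\begin{itemize}
\item[(a)] if $x$ has height $\ge k$, it keeps this property with probability at
least $1-k\epsilon$;
\item[(b)] with probability at least $1-2k\epsilon$, after the deletion either $x$
has height $\ge k$ or $\cC_x$ has kept at least half of its mass.
\end{itemize}

To see this, let the bonds die at rate one for a time $-\ln(1-\epsilon)$. While
the height of $x$ is at least $k$, some site of $\cC_x$ is separated from $x$ by
exactly $k$ grey bonds. The death of any other bond leaves this site connected to
$x$, and these $k$ bonds still separate it from $x$. The property is therefore
lost at rate at most $k$, and it survives with probability at least
$(1-\epsilon)^k\ge1-k\epsilon$. This is (a).

For $y\in\cC_x$, the property ``$x$ has height $\ge k$ or is connected to $y$'' is
also lost at rate at most $k$, since fewer than $k$ bonds separate $x$ from $y$
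when the height is less than $k$. Sum over $y$ with weights $m_y$. The lost
fraction of mass, counted on the event that the final height is less than $k$,
has mean at most $k\epsilon$. Markov's inequality gives (b).

\section{Long chains in independent percolation}
\label{chains}

We need a class of models which is closed under contraction of bonds. Take a
finite set of sites and an intensity $J_e\ge0$ for each pair $e$ of distinct
sites. Under $\PP_t$ the pairs carry independent Poisson numbers of bonds, with
means $tJ_e$. We call the configuration $\omega$ and set
\[
|J|=\sum_eJ_e,\qquad m_x=\sum_{e\ni x}J_e,\qquad\text{so that}\quad
\sum_xm_x=2|J| .
\]
Sites of zero mass are discarded. From now on $t\in[\frac12,1]$, and $K$ denotes
absolute constants which may change from line to line.

Let $R_t(s)$ be the mean number of grey bonds of depth at least $s$. The aim of
this section is to prove that {\em there is an absolute constant $\zeta\in(0,1)$
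such that, for all $J$ and all $s>0$,}
\begin{equation}
R_1(s)\le K|J|\,s^{-1-\zeta}.
\label{chain}
\end{equation}
We first show that $sR(s)/|J|$ is as small as we wish on at least one scale of a
bounded range. We then show that such gains multiply.

With $D_eF=F(\omega+e)-F(\omega)$, the standard formulae of Mecke and Russo are
\begin{equation}
\EE_t\sum_{b\in\omega}F(b,\omega-b)=t\sum_eJ_e\,\EE_tF(e,\omega),\qquad
\frac d{dt}\EE_tF=\sum_eJ_e\,\EE_tD_eF .
\label{mecke}
\end{equation}
On several occasions we declare each bond {\sl late} independently with
probability $\epsilon$, and {\sl early} otherwise. The early and late bonds are
independent configurations with parameters $(1-\epsilon)t$ and $\epsilon t$.

\subsection{Exploration of a cluster}

Start from a set of sites and examine, one at a time, the pairs which touch the
sites found so far. Read the bonds of the pair $e$ from the next interval of
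length $J_e$ of a Poisson process $\Pi$ of rate $t$ on the half-line. The length
used, including the current pair, never exceeds the mass already found.

Let $A$ be the event that the mass found reaches a given threshold, not larger
than $n$. It is determined by $\Pi$ on $[0,n]$, through a rule which does not
depend on $t$. Thus $t\,d\PP_t(A)/dt=\EE_t[(\Pi(n)-tn)1_A]$. For $n\ge1$ the
$L^{10}$ norm of $\Pi(n)-tn$ is at most $K\sqrt n$, for every $t\le1$. Since
$\PP_t(A)$ increases with $t$, H\"older's inequality gives
\begin{equation}
\PP_t(A)-\PP_{(1-\epsilon)t}(A)\le K\epsilon\sqrt n\;\PP_t(A)^{9/10}
\qquad(n\ge1,\ \epsilon\le\tfrac12).
\label{shift}
\end{equation}

Let $\cC$ be a connected configuration containing $x$, with $N(\cC)$ bonds, and
let $J(\cC)\le m(\cC)$ be the total intensity of the pairs which touch it. For
every $t>0$,
\begin{equation}
\PP_t(\cC_x=\cC)={\rm const}\cdot t^{N(\cC)}e^{-tJ(\cC)} .
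\label{weight}
\end{equation}
Put $Z(\cC)=N(\cC)-tJ(\cC)$. Then $Z(\cC_x)$ is the value of the martingale
$\Pi(u)-tu$ at $u=J(\cC_x)$, so by Doob's inequality
\begin{equation}
\EE_t\big[Z(\cC_x)^2;\ m(\cC_x)<n\big]\le4n\qquad(n>0).
\label{doob}
\end{equation}

\subsection{Grey bonds with two heavy sides}
\label{heavy}

This step is the argument of~\cite{akn,h1,h2}. Fix $n>0$ and put
\[
g(a)=1-e^{-a/n},\qquad \Phi=\sum_{\cC}g(m(\cC)),\qquad
B_t(n)=\EE_t\sum_{b\ {\rm grey}}g(a_b)\,g(a_b'),
\]
where $a_b,a_b'$ are the masses of the sides of $b$. The mean number of grey bonds
with $w(b)\ge n$ is at most $KB_t(n)$. For $M$ a power of two, let
\[
\mu_t(n,M)=\frac1{2|J|}\sum_xm_x\,\PP_t\big(n/M\le m(\cC_x)<nM\big)\le1 .
\]

Since $g(a)+g(a')-g(a+a')=g(a)g(a')$, eq.~(\ref{mecke}) gives
$t\,d\,\EE_t\Phi/dt=-B_t(n)$. Computing the same derivative from
eq.~(\ref{weight}), we find
\[
B_t(n)=-\sum_xm_x\,\EE_t\Big[\frac{g(m(\cC_x))}{m(\cC_x)}\,Z(\cC_x)\Big].
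\]
By eq.~(\ref{doob}) and the Cauchy-Schwarz inequality, the event
$2^jn\le m(\cC_x)<2^{j+1}n$, with $j\in\mathbb Z$, contributes to the expectation at
most $Kn^{-1/2}2^{-|j|/2}$ times the square root of its probability. Summing over
$j$ and $x$, and using the concavity of the square root, we obtain
\begin{equation}
B_t(n)\le K|J|\,n^{-1/2}\big(\mu_t(n,M)^{1/2}+M^{-1/2}\big).
\label{akn}
\end{equation}
In particular $B_t(n)\le K|J|n^{-1/2}$.

\subsection{Grey bonds with a tall and light side}

We now show that a chain of $r$ bonds rarely fits into a mass much smaller than
$r^2$. Let $A_x(r,n)$ be the event that $m(\cC_x)\ge n$ and that there is a chain of
$r$ bonds from $x$ whose last bond leaves a mass less than $n$ on the side of $x$.
We claim that
\begin{equation}
\PP_t(A_x(r,n))\le Kn^4/r^8\qquad(r\ge4,\ n>0).
\label{rooted}
\end{equation}
On this event the exploration from $x$ must find all $r$ bonds in order to reach
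the mass $n$. The probability is thus at most $\PP(\Pi(n)\ge r)\le n^r/r!$, which
settles the case $n<1$. For $n\ge1$ and $r<32$ there is nothing to prove.

In the remaining case declare bonds late with probability $\epsilon=16/r$. Let
$W_i$ be the set of sites which can be reached from $x$ using at most $i$ late
bonds, let $W_{-1}=\emptyset$, and put
\[
u_i=\PP_t\big(m(W_{i-1})<n\le m(\cC_x)\big).
\]
Condition on $W_{i-1}$ and on the early and late bonds which touch it, and suppose
that $m(W_{i-1})<n$. The other bonds keep their original law. The rest of $\cC_x$
is found by exploring outside $W_{i-1}$ from the outer ends of the known bonds
(from $x$, if $i=0$). The rest of $W_i$ is found by the same exploration with early
bonds only. Hence the conditional probability of $m(W_i)<n\le m(\cC_x)$ is the
left-hand side of eq.~(\ref{shift}), where $\PP_t(A)$ is the conditional
probability of $m(\cC_x)\ge n$. By Jensen's inequality,
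\[
u_{i+1}\le K\epsilon\sqrt n\;u_i^{9/10}.
\]
As $u_i\le1$ and $\sum_{i=0}^{15}(9/10)^i>8$, it follows that
$u_{16}\le K(\epsilon\sqrt n)^8$.

Given a configuration in $A_x(r,n)$, the number of late bonds in the chain is
binomial with mean $16$, so it is at least $16$ with probability at least $1/2$.
When this happens $W_{15}$ does not cross the last bond of the chain, and
$m(W_{15})<n$. Thus $\PP_t(A_x(r,n))\le2u_{16}$, which proves eq.~(\ref{rooted}).

Next we turn this into a count of bonds. Let $Q(r,w)$ be the mean number of grey
bonds with $h(b)=r$ and $w(b)<w$. Descending one step along a longest chain shows
that $Q(r+1,w)\le Q(r,w)$. A lower side counted by $Q(4,w)$ has mass less than $w$
and at least four bonds. Eq.~(\ref{mecke}) and the exploration therefore give
\[
Q(4,w)\le2|J|\,\PP(\Pi(w)\ge3)\le|J|w^3 .
\]

Take a bond $b$ counted by $Q(2r,w)$ and descend $r$ steps along a longest chain,
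to a bond $b'$ with $h(b')=r$. The map $b\mapsto b'$ is injective, so the bonds with
$w(b')<w/8$ contribute at most $Q(r,w/8)$. For the others $w/8\le w(b)<w$, and one
of the values $n\in\{w/4,w/2,w\}$ satisfies $w(b)<n\le2w(b)$. The whole cluster
has mass at least $2w(b)$. Hence $A_x(r,n)$ occurs for every site $x$ below $b'$.
Distinct bonds with the same value of $h$ have disjoint lower sides, and those
considered here have mass at least $w/8$. Therefore
\[
Q(2r,w)\le Q(r,w/8)+\frac8w\sum_xm_x\sum_{n\in\{w/4,w/2,w\}}\PP_t(A_x(r,n))
\le Q(r,w/8)+K|J|\frac{w^3}{r^8}.
\]
Since $8^{-3}<2^{-8}$, induction along $r=4,8,16,\dots$ gives
$Q(r,w)\le K|J|w^3/r^8$ for all $w$, and monotonicity extends this to all $r\ge4$.
Summing over $r\ge k$,
\begin{equation}
\EE_t\,\#\{b:\ h(b)\ge k,\ w(b)<\delta k^2\}\le K|J|\,\delta^3/k
\qquad(k\ge4,\ \delta>0).
\label{thin}
\end{equation}

\subsection{Choice of a scale}

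A grey bond of depth at least $k$ has $h(b)\ge k$. Either it is counted in
eq.~(\ref{thin}) or it has $w(b)\ge\delta k^2$. By eq.~(\ref{akn}),
\begin{equation}
R_t(k)\le\frac{K|J|}k\Big[\delta^3+(\delta M)^{-1/2}
+\delta^{-1/2}\mu_t(\delta k^2,M)^{1/2}\Big].
\label{three}
\end{equation}
The first two terms in the bracket are made small by fixing first $\delta\le1$ and
then $M\ge4$.

For the third, try $k=M,M^2,\dots,M^I$. The intervals
$[\delta k^2/M,\delta k^2M)$ are disjoint, so one of these $k$ has
$\mu_1(\delta k^2,M)\le1/I$. Put $\epsilon=1/(100k)$. By eq.~(\ref{weight}),
\[
\PP_{1-\epsilon}(\cC_x=\cC)^2=e^{\epsilon^2J(\cC)}\,
\PP_1(\cC_x=\cC)\,\PP_{(1-\epsilon)^2}(\cC_x=\cC),
\]
and $\epsilon^2J(\cC)\le M$ when $m(\cC)$ lies in the chosen interval. The
Cauchy-Schwarz inequality gives $\mu_{1-\epsilon}(\delta k^2,M)\le(e^M/I)^{1/2}$,
which is small for large $I$.

None of $\delta$, $M$, $I$ depends on $J$. We conclude that {\em there is an
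absolute constant $k_1$ such that, for every $J$, some integer $k\in[4,k_1]$
satisfies}
\begin{equation}
R_{1-\epsilon}(k)\le\frac{|J|}{3200\,k},\qquad\epsilon=\frac1{100k}.
\label{good}
\end{equation}

\subsection{Renormalization}

Let $\psi(s)\le1$ be the supremum of $R_1(s)/|J|$ over all finite sets of sites and
all intensities. We show that for every integer $k\ge1$, with $\epsilon=1/(100k)$,
\begin{equation}
R_1(s)\le4\,\psi(\epsilon s/4)\,R_{1-\epsilon}(k)\qquad
\text{if }\ \epsilon s\ge100 .
\label{rg}
\end{equation}

Take $t=1$ and declare bonds late with probability $\epsilon$. Call a pair of
sites {\sl eligible} if, in the early configuration, its sites lie in different
clusters and both have height at least $k$. Call a bond {\sl effective} if it is
late and sits on an eligible pair. Contract all the bonds which are not
effective, and discard the effective bonds whose ends are thereby identified.
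Let $\omega'$ be the resulting configuration.

Eligibility depends only on the early bonds. Hence, given all the bonds which
are not effective, $\omega'$ is again a model of our class. Its total intensity is
at most $\epsilon\sum_{e\ {\rm eligible}}J_e$, and by eq.~(\ref{mecke}) this quantity
has mean $\epsilon R_{1-\epsilon}(k)/(1-\epsilon)$. So
\begin{equation}
\EE\,\#\{\text{grey bonds of $\omega'$ of depth}\ge\epsilon s/4\}
\le2\epsilon\,\psi(\epsilon s/4)\,R_{1-\epsilon}(k).
\label{upper}
\end{equation}

For a lower bound, fix $\omega$ and a grey bond $b$ of depth at least $s$. Condition
on $b$ being late, which has probability $\epsilon$. By sect.~\ref{dilution}(a), $b$
fails to be effective with probability at most $2k\epsilon=0.02$.

On each side of $b$ take a chain of $\lceil s\rceil$ bonds from the end of $b$, and
drop its first $k$ and last $k$ members. Each remaining bond has depth at least
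$k$ in $\omega-b$. Given that it is late, it too fails to be effective with
probability at most $0.02$. The number $X$ of late bonds in this shortened chain
is binomial, with mean $\bar X\ge\epsilon(s-2k)\ge0.99\,\epsilon s$. The number $X'$
of those which are late but not effective has mean at most $0.02\bar X$. The
inequalities of Chebyshev and Markov give
\[
\PP(X<\bar X/2)\le4/\bar X\le0.05,\qquad \PP(X'>\bar X/5)\le0.1 .
\]
Thus, with conditional probability at least $1-0.02-2(0.15)>1/2$, the bond $b$ is
effective and each of its two chains contains at least $0.3\bar X\ge\epsilon s/4$
effective bonds.

When other bonds are contracted, a grey bond stays grey and separates the same
sites. On the above event $b$ therefore has depth at least $\epsilon s/4$ in
$\omega'$. The left-hand side of eq.~(\ref{upper}) is then at least
$\epsilon R_1(s)/2$, and eq.~(\ref{rg}) follows.

We can now prove eq.~(\ref{chain}). Define $\zeta$ by $(400k_1)^\zeta=2$ and put
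$s_0=10^4k_1$. Given $J$ and $s\ge s_0$, choose $k$ as in eq.~(\ref{good}) and let
$s'=s/(400k)$. Eqs.~(\ref{good}) and (\ref{rg}) give
\[
s^{1+\zeta}\,\frac{R_1(s)}{|J|}\le\frac{(400k)^{1+\zeta}}{800k}\,
s'^{\,1+\zeta}\psi(s')\le s'^{\,1+\zeta}\psi(s').
\]
Hence $s^{1+\zeta}\psi(s)$ is at most the supremum of the same function on
$(0,s/2]$. On $(0,s_0]$ this function is at most $s_0^{1+\zeta}$, and by induction
the same bound holds everywhere.

\section{Locality of the cutting pairs}
\label{pairs}

\subsection{Independent bonds}

We stay in the setting of sect.~\ref{chains}, with $t=1$. Fix an integer $k\ge1$ and
$n\in(0,\infty]$. For a black bond $b$ let $\ell_b$ be the size of its necklace. Let
$F_b$ be the set of bonds $b'\ne b$ of this necklace such that, in $\omega-b-b'$, each
end of $b$ has height at least $k$ or lies in a cluster of mass at least $n$.

Choose $i=\min(|F_b|,k)$ members of $F_b$, and delete each bond of $\omega$ with
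probability $\epsilon=1/(8k)$. With probability $i\epsilon(1-\epsilon)^i\ge i\epsilon/2$,
the bond $b$ is kept and exactly one of the chosen bonds is deleted. In this case
$b$ becomes grey. By sect.~\ref{dilution}, with conditional probability at least
$1-4k\epsilon=1/2$, each of its ends still has height at least $k$ within its side,
or a side of mass at least $n/2$. Looking at the lower side, we then have
$h(b)\ge k$ or $w(b)\ge n/2$.

The diluted configuration has law $\PP_{1-\epsilon}$. We count its bonds with
$h(b)\ge k$ by eq.~(\ref{hd}) and eq.~(\ref{chain}), applied to $(1-\epsilon)J$, and
those with $w(b)\ge n/2$ by eq.~(\ref{akn}). This gives
\begin{equation}
\EE\sum_b\min(|F_b|,k)\le K|J|\big(k^{-\zeta}+k\,n^{-1/2}\big).
\label{Fb}
\end{equation}

Take first $n=\infty$. If $\ell_b>3k$, at least $k$ choices of $b'$ leave $k$ or more
bonds of the necklace on each side of $b$, so that $|F_b|\ge k$. The mean number of
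bonds with $\ell_b>3k$ is therefore at most $K|J|k^{-1-\zeta}$. A sum over dyadic
scales gives
\begin{equation}
\EE\sum_b\ell_b\,1\{\ell_b>3k\}\le K|J|\,k^{-\zeta}.
\label{neck}
\end{equation}
With $k=1$ we see that the mean number of all cutting pairs is at most $K|J|$.

Now take $n$ finite. If both parts of the cutting pair $\{b,b'\}$ have mass at least
$n$, then $b'\in F_b$. We use eq.~(\ref{Fb}) for the bonds with $\ell_b\le3k$, for
which $|F_b|\le3\min(|F_b|,k)$, and eq.~(\ref{neck}) for the others. With
$k=\lceil n^{1/4}\rceil$ and $\lambda=\zeta/4$ we obtain, for $n\ge1$,
\begin{equation}
\EE\,\#\{\text{cutting pairs with both parts of mass}\ge n\}\le K|J|\,n^{-\lambda}.
\label{ppairs}
\end{equation}
For $n<1$ this follows from the bound on all pairs. Replacing $J$ by $tJ$ changes
the masses by a factor of at most two, so these bounds hold for all
$t\in[\frac12,1]$.

\subsection{FK clusters}

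Let $q=1$ and give each link of $\Lambda$ the intensity $2\beta$. The links which
carry at least one Poisson bond form the percolation configuration $G$. Given
$G$, each of them carries exactly one bond, independently, with probability
$2\beta/v$. A cutting pair of $G$ made of two such links is a cutting pair of
$\omega$ with the same parts, and a part with $n$ sites has mass at least $2\beta n$.
By eq.~(\ref{ppairs}),
\[
\bra N(H_2^{(n)})\ket\le K\,v^2(2\beta)^{-1-\lambda}\,N\,n^{-\lambda}.
\]
For $q>1$, select each cluster with probability $1/q$ and apply this bound to the
graph induced by the selected sites, which has at most $N$ links. Each cutting
pair is selected with probability $1/q$. This proves eq.~(\ref{res3}).

\section{Cluster description of thermal observables}
\label{thermal}

\subsection{Internal energy}
\label{energy}

For any $q\ge1$ put $Y_e=(\tau/\pi_e)\,1\{e\in G\}$. This equals $1$ on grey bonds,
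$\rho$ on black bonds and $0$ on empty links, so that
\[
T\equiv\sum_eY_e=N_G-(1-\rho)N_B .
\]
Write $D_eF=F(G\cup e)-F(G\setminus e)$. Summing over the two states of $e$ gives,
for every function $F$,
\begin{equation}
\bra(Y_e-\tau)F\ket=\tau\,\bra(1-\pi_e)\,D_eF\ket .
\label{ibp}
\end{equation}
For $F=1$ this is the Ward identity of~\cite{cgn}. We add to it a sign property.
Inserting $e$ can turn a grey bond black but never the reverse, and for $f\ne e$
\begin{equation}
D_eY_f=-(1-\rho)\,1\big\{\{e,f\}\in H_2(G\cup e)\big\}\le0 .
\label{sign}
\end{equation}

As in Stein's method for concentration~\cite{chat}, we convert this into a
differential inequality. For $z>-1$ let $P(z)=\bra\prod_e(1+zY_e)\ket$. Then
\[
(1+\tau z)P'(z)-N\tau P(z)=\sum_e\Big\bra(Y_e-\tau)\prod_{f\ne e}(1+zY_f)\Big\ket .
\]
All the factors $1+zY_f$ are positive. By eqs.~(\ref{ibp}) and (\ref{sign}) the
right-hand side is $\le0$ for $z\ge0$ and $\ge0$ for $z\le0$. Hence
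$P(z)/(1+\tau z)^N$ is largest at $z=0$, where it equals one. Now take
$z=e^\theta-1$ and note that $e^{\theta y}\le1+zy$ for $0\le y\le1$. With Hoeffding's
lemma we get
\begin{equation}
\bra e^{\theta T}\ket\le(1-\tau+\tau e^\theta)^N\le e^{\theta N\tau+\theta^2N/8}.
\label{mgf}
\end{equation}
The first inequality is an equality when $\Lambda$ is a tree. Eq.~(\ref{mgf}) holds
for all $q\ge1$, even at a first order transition, where $N_G$ itself may
fluctuate by an amount of order $N$.

For $q=2$ we have $2\tau/p=1+\tau$ and $2(1-\rho)/p=1/S$. Since $\cE=2N_+-N$,
\[
\Delta=\frac2p\big[(pN_+-N_G)+(T-N\tau)\big].
\]
Given the spins, $N_G$ is binomial with parameters $N_+$ and $p$, so that
$\bra e^{\theta(pN_+-N_G)}\ket\le e^{\theta^2N/8}$. Combining this with
eq.~(\ref{mgf}) by the Cauchy-Schwarz inequality proves eq.~(\ref{res1}). In
particular
\[
\PP\big(|\Delta|\ge x\sqrt N\big)\le2e^{-p^2x^2/8}.
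\]
The order $\sqrt N$ is optimal, because on a tree $\Delta$ is a sum of $N$
independent, identically distributed terms.

Along any sequence of graphs with $C/N\to\infty$ and $\beta$ bounded away from zero,
all the moments of $\Delta/\sqrt C$ tend to zero. Thus $\cE$ and $N_B/S$, centred and
divided by $\sqrt C$, have the same limiting laws and the same limiting moments.
At this order the cutting triplets and higher families anticipated
in~\cite{cg} are not needed.

\subsection{Specific heat}
\label{heat}

Let $q=2$. From $s_e^2=1$ and eq.~(\ref{cglinks}) we have
$S^2\bra(s_e-\tau)^2\ket=pv(1-\bra\chi_e\ket)$, where $pv=4\sinh^2\beta$. Adding the
terms with $e\ne f$ gives the representation of~\cite{cg} in the form
\begin{equation}
S^2N\Gamma=S^2C-\Var\,N_B=2\bra N(H_2)\ket+pvN-(1+pv)\bra N_B\ket .
\label{gamma}
\end{equation}

By eq.~(\ref{res3}) this is of order $N$. An explicit constant comes from the
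variance of $T$. On the event in eq.~(\ref{sign}) we have $\pi_e=p$, and the event
has probability $\PP(\{e,f\}\in H_2)/p$. Eq.~(\ref{ibp}) then gives
\[
\bra Y_eY_f\ket-\tau^2=-\rho(1-\rho)(1-p)\,\PP(\{e,f\}\in H_2),\qquad
\bra Y_e^2\ket=\tau-\rho(1-\rho)\bra\chi_e\ket ,
\]
and therefore
\[
0\le\Var\,T=N\tau(1-\tau)-\rho(1-\rho)
\big[\bra N_B\ket+2(1-p)\bra N(H_2)\ket\big].
\]
For $q=2$ one has $\tau(1-\tau)=2p\,\rho(1-\rho)$, so that $\bra N(H_2)\ket\le vN$.
Since $0\le\bra N_B\ket\le pN$, eq.~(\ref{gamma}) yields
$-p(1-p)\le S^2\Gamma\le(2+p)v$. Thus $S^2|\Gamma|\le3v\le6S$, which is
eq.~(\ref{res2}).

It remains to take the thermodynamic limit. Consider periodic lattices of sides
$L_j\to\infty$ at couplings $\beta_j\to\beta>0$. Raoufi~\cite{raoufi} proved that for
$q=2$ the free and wired FK measures on $\mathbb Z^d$ coincide at every $\beta$; call
this measure $\phi_\beta$. In a fixed box the periodic measure lies between the free
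and the wired ones~\cite{grc}, and these are continuous in the coupling. Our
measures therefore converge to $\phi_\beta$ on local functions.

The variable $\chi_e$ is not local. However, it differs from the indicator that $e$
lies on a loop within distance $r$ only if, with $e$ removed, both ends of $e$ reach
distance $r$ without being connected within that distance. This is a local event.
Its $\phi_\beta$ probability tends to zero as $r\to\infty$, because $\phi_\beta$ has at
most one infinite cluster and $e$ is empty with conditional probability at least
$1-p$~\cite{grc}. Hence $\bra\chi_eF\ket\to\phi_\beta(\chi_eF)$ for every local $F$.

Let $y_n(e)$ be the number of links $f$ such that $e$ and $f$ are precisely the bonds
leaving some set of fewer than $n$ sites which is connected in $G$. This is a
local function, and
\[
2N(H_2)=\sum_e\chi_e\,y_n(e)+2N(H_2^{(n)}).
\]
By eq.~(\ref{res3}) the mean of the last term, divided by $N$, tends to zero as
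$n\to\infty$, uniformly in $j$. All links are equivalent by symmetry. Thus
$\bra N(H_2)\ket/N$ and $\bra N_B\ket/N$, and with them $\Gamma$, converge to limits
which depend only on $\beta$. Since this holds for every sequence $\beta_j\to\beta$,
the convergence is locally uniform and the limit is continuous.

As an example, at the critical point of the $L\times L$ square lattice $S=1$ and
$C/L^2=(8/\pi)\ln L+{\rm const}+o(1)$~\cite{ff}. It follows that, with a different
constant,
\[
\Var\,N_B/L^2=(8/\pi)\ln L+{\rm const}+o(1).
\]

\subsection{The percolation free energy}
\label{perc}

Let $q=1$. Give every link of a periodic hypercubic lattice the same intensity
$J_0$, so that $p=1-e^{-tJ_0}$. As $J_0$ varies, the intervals $\frac12<t<1$ cover all
$p\in(0,1)$. In this subsection the constants $K'$ may depend on $J_0$. Fix $n\ge1$ and
take $g$ and $\Phi$ as in sect.~\ref{heavy}. The mean number of clusters is
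\[
{\cal F}(t)=\EE_t\Phi+{\cal F}_n(t),\qquad
{\cal F}_n(t)=\EE_t\sum_\cC e^{-m(\cC)/n}.
\]

The second term is smooth. A given connected subgraph $\cC$ of the lattice is a
cluster with probability $p^i(1-p)^j$, where $1\le i+j\le m(\cC)/J_0$. The third
derivative of this probability is at most $K'm(\cC)^3$ times the probability
itself. Since $m^2e^{-m/n}\le n^2$, we get $|{\cal F}_n'''|\le K'Nn^2$.

For the first term we apply eq.~(\ref{mecke}) twice. The difference $D_eD_f\Phi$
vanishes except in two cases.
\begin{itemize}
\item The links $e$ and $f$ join the same two clusters, of masses $a$ and $a'$. Then
it equals $g(a)g(a')$.
\item They join a cluster of mass $a_0$ to two other, distinct, clusters of masses
$a$ and $a'$. Then it equals $-g(a)\,e^{-a_0/n}g(a')$.
\end{itemize}
Thus $t^2\,d^2\EE_t\Phi/dt^2$ is the mean of the sum of these weights over the
ordered pairs of distinct bonds of $\omega$, the clusters being those left when the
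pair is removed.

Pairs of the first kind are the cutting pairs. Their weight is at most one, and
at most $n^{-1/2}$ if $\min(a,a')<\sqrt n$. By eq.~(\ref{ppairs}) they contribute at
most $K|J|n^{-\lambda/2}$.

For the second kind, mark each site $x$ independently with probability $g(m_x)$.
The modulus of the weight is the probability that both outer parts contain a mark
and the middle part does not. Consider the grey bonds with marks on both sides.
After contraction of all other bonds they form a forest, which we cut into paths
at its marked vertices and branch points. We must count the pairs of bonds which
lie on the same path, and their number is at most the sum of the squared lengths
of the paths.

The mean total length of the paths is $B_t(n)\le K|J|n^{-1/2}$. On a path of length
at least $4k$, at least half of the bonds have depth at least $k$. By
eq.~(\ref{chain}) such paths have mean total length at most $K|J|k^{-1-\zeta}$.
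Splitting at the length $4k$ and summing over dyadic scales, we bound the second
contribution by $K|J|(kn^{-1/2}+k^{-\zeta})$. For $k=\lceil n^{1/4}\rceil$ this is at
most $K|J|n^{-\lambda}$.

Putting the estimates together and choosing $n=|t-t'|^{-1/3}$, we find
\begin{equation}
|{\cal F}''(t)-{\cal F}''(t')|\le K'N\big(n^2|t-t'|+n^{-\lambda/2}\big)
\le2K'N\,|t-t'|^{\lambda/6}.
\end{equation}
Moreover $|{\cal F}'|\le|J|$ and $0\le{\cal F}''\le K'N$, because $t^2{\cal F}''$ is
twice the mean number of cutting pairs of $\omega$. Finally ${\cal F}/L^d$ is the
mean inverse number of sites in the cluster of the origin, and it converges to
$\kappa(p)$ as $L\to\infty$. By the Arzel\`a-Ascoli theorem the first two derivatives
converge as well, and $\kappa''$ inherits the H\"older bound.

\section{Conclusions}
\label{conclu}

The black bonds represent the energy in a much stronger sense than equality of
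mean values, and no property of the lattice is needed for this. We have shown
that:
\begin{itemize}
\item the energy and the rescaled number of black bonds differ by a sub-Gaussian
remainder of the optimal order $\sqrt N$, on every graph and at every temperature;
\item the variance of $N_B$ reproduces the specific heat up to a bounded term per
link, which on hypercubic lattices is continuous through the critical point;
\item long chains of grey bonds in independent percolation, and cutting pairs
with two large parts for every $q\ge1$, obey power bounds with exponents which do
not depend on the graph;
\item the free energy of bond percolation has a H\"older continuous second
derivative in every dimension.
\end{itemize}

Two limitations should be noted. The exponent $\zeta$ produced by the proof is
extremely small, and we do not know its best value. The range $q<1$ is not
covered, since there the sign in eq.~(\ref{sign}) is reversed and the selection of
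clusters is not available. The two-dimensional analysis of~\cite{ewf} indicates
that eq.~(\ref{res3}) fails for small $q$. It would be interesting to know whether
it survives on all graphs for $q$ slightly below one.

\end{document}
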